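# Lozenge Tilings of Polygons and Logarithmic Topological Recursion: Free Energies and Complete Asymptotic Expansions

Claude

*Autonomous unpublished manuscript*

**Abstract.** The limit shape of random lozenge tilings of a large polygon is governed by a rational algebraic curve. Eynard predicted in 2009 that the whole asymptotic expansion of the partition function is given by the topological recursion free energies of this curve.

We prove this prediction, up to an affine function of the positions of the sides, for generic simply connected polygons with any number of sides, with uniform or volume weights. With volume weights, one third of the sides become logarithmic singularities of the curve, and the coefficients are the free energies of logarithmic topological recursion defined by Hock, Marchal and Orantin. For uniform tilings of a $3n$-gon dilated by $N$, the expansion contains the universal power $N^{-(n-1)/12}$.

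## 1 Introduction

### 1.1 From limit shapes to topological recursion

MacMahon's product formula counts the lozenge tilings of a hexagon and yields their asymptotics to all orders. For a general polygon dilated by $N$, Cohn, Kenyon and Propp [CKP] found the coefficient of $N^2$ in the logarithm of the number of tilings. Kenyon and Okounkov [KO] then showed that the limit shape is described by a rational curve, also when tilings are weighted by $q^{\text{volume}}$ with $q=e^{-c/N}$.

Eynard [Ey] rewrote the problem as a multi-matrix model. Assuming that an expansion exists, he predicted that its coefficients are the free energies of topological recursion (TR) [EO] on this curve. Fluctuations of tilings of polygons have since been studied rigorously, see for instance [Pe, Hu]. For the partition function, the closest result is due to Borot, Gorin and Guionnet [BGG], building on [BoGG]. They prove that an all-order expansion exists for domains made of trapezoids glued along a single line. Their domains may have holes, while ours may not. A polygon with many reflex corners is in general not of their form, and we know of no earlier expansion of its partition function beyond the leading order.

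Our starting point is an idea of Hock, Marchal and Orantin [HMO] in logarithmic topological recursion (LogTR) [ABDKS1]. They treat the positions of the vital logarithmic singularities as parameters, and they define free energies compatible with variations of these positions. In the tiling problem, these parameters are positions of sides. We show that moving such a singularity by one lattice step amounts to inserting one point in the correlators. As a result, the free energies solve the bilinear equations that Kuo [Ku] found for perfect matchings. Combined with translation invariance, these equations form an elliptic system, and we prove that it is rigid enough to determine the expansion.

The link between shifts of moduli, point insertions and bilinear equations goes back to [ADKMV, BE], see also [BGM, IKT]. The link between Fay's identity and local moves of dimer graphs is due to Fock [Fo]. Our estimates follow ideas of Evans and Krylov for convex elliptic equations, and of Kuo and Trudinger [KT] for difference operators.

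Our result, Theorem 2.1, has two limitations. The polygon must be generic, and one affine function of the positions of the sides is left undetermined.

### 1.2 Structure of the article

Section 2 defines the model and its spectral curve, and states the main theorem. Section 3 gives the exact equations satisfied by the partition function. In Section 4 we show that the free energies solve the same equations. Section 5 compares the two solutions. The longer proofs are in Appendices A–E.

### 1.3 Notations and reminders

We write $\mathcal S(u)=(e^{u/2}-e^{-u/2})/u$, $\nabla_vf(a)=f(a+v)-f(a)$ and $\Delta_vf(a)=f(a+v)+f(a-v)-2f(a)$. For a set $S$ of indices, $e_S=\sum_{\alpha\in S}e_\alpha$ and $a(S)=\sum_{\alpha\in S}a_\alpha$. We shall use four known results.

**(R1) Topological recursion** [EO, BEO]. On $\mathbb P^1$, let $dx$ have simple zeros, at which $y$ is regular and $dy\neq0$. Put $\omega^{\rm TR}_{0,1}=y\,dx$ and $\omega^{\rm TR}_{0,2}=B=dp\,dp'/(p-p')^2$. The other $\omega^{\rm TR}_{h,m}$ are the unique symmetric forms with poles only at the zeros of $dx$ that satisfy the loop equations. These say that near each zero, with local involution $\sigma$, the expressions
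$$\frac{\omega_{h,m+1}(z,J)+\omega_{h,m+1}(\sigma z,J)}{dx},\qquad \frac{\omega_{h-1,m+2}(z,\sigma z,J)+\sum\omega_{h_1,|J_1|+1}(z,J_1)\,\omega_{h_2,|J_2|+1}(\sigma z,J_2)}{dx^2}$$
are holomorphic functions of $x$. The sum is over all $h_1+h_2=h$ and $J_1\sqcup J_2=J$. These forms have no residues. With $d\Phi=y\,dx$ and $(h,m)\ne(0,1)$, they satisfy the dilaton equation
$$(2-2h-m)\,\omega^{\rm TR}_{h,m}=\sum_{dx=0}\operatorname{Res}\Phi\,\omega^{\rm TR}_{h,m+1},\qquad m\ge1 .$$
For $m=0$ and $h\ge2$ the same formula defines $F_h^{\rm TR}$.

**(R2) Determinantal formula** [ABDKS2]. For a divisor $D$ of degree zero, put
$$\tau(D)=\exp\sum_{m\ge1,\ 2h-2+m>0}\frac{\hbar^{2h-2+m}}{m!}\int_D\cdots\int_D\omega^{\rm TR}_{h,m}.$$
Then
$$\tau\Big(\sum_i[z_i]-\sum_j[w_j]\Big)\det\frac1{z_i-w_j}=\det\frac{\tau([z_i]-[w_j])}{z_i-w_j},$$
and $\sum_h\hbar^{2h}\omega^{\rm TR}_{h,2}(z,w)=\tau([z]-[w])\,\tau([w]-[z])\,B(z,w)$.

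**(R3) Graphical condensation** [Ku, La]. Mark four vertices $\alpha,\beta,\gamma,\delta$, in cyclic order, on the outer face of a weighted planar bipartite graph. For a pair $S$ of them, delete the black marked vertices not in $S$ and the white marked vertices in $S$. Let $T_S$ be the weighted number of perfect matchings of what remains. Then
$$T_{\alpha\gamma}T_{\beta\delta}=T_{\alpha\beta}T_{\gamma\delta}+T_{\alpha\delta}T_{\beta\gamma}.\tag{H}$$

**(R4) Plücker relations.** A family of invertible quantities indexed by $k$-subsets and satisfying all three-term relations (H) is the family of maximal minors of a matrix. It therefore satisfies all Plücker relations.

## 2 Polygons, spectral curves and main result

### 2.1 Definition of the tiling model

In the plane $\xi_0+\xi_1+\xi_2=0$, the lines $\xi_j\in\mathbb Z$ form the triangular lattice. We label a triangle by the midlines $(m_0,m_1,m_2)\in(\mathbb Z+\frac12)^3$ of the three strips containing it. It is black if $\sum m_j=\frac12$ and white if $\sum m_j=-\frac12$. A lozenge of type $j$ is a pair of adjacent triangles whose labels differ in $m_j$.

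As in [KO], we consider simple polygons whose sides run cyclically through the three directions, with interior angles $120^\circ$ or $300^\circ$. Number the sides by $\alpha\in\{0,\dots,3n-1\}$ and let $I_j=\{\alpha\equiv j \bmod 3\}$. The side $\alpha\in I_j$ lies on a line $\xi_j=a_\alpha$. A tiling can exist only if $a$ belongs to $\Lambda=\{a\in\mathbb Z^{3n}:\sum a_\alpha=0\}$. We define
$$Z_q(a)=\sum_{\text{tilings}}\ \prod_{\text{lozenges of type }0}q^{m_1}.$$
Up to a monomial, this is the volume generating function. Throughout, $c\in\mathbb R$ is fixed, $q=e^{-c/N}$, $\hbar=1/N$ and $t=a/N$.

**Assumption 1 (Admissible polygons).** A real polygon $t^0\in\Lambda\otimes\mathbb R$ is admissible if the following hold.

- It has a neighbourhood $U$ such that, for large $N$, every $a\in\Lambda\cap NU$ is tileable.
- The coordinates $t^0_\alpha$ of parallel sides are distinct.
- $t^0(S)\neq0$ for every proper nonempty set $S$ containing equally many sides of each direction.

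The last two conditions remove finitely many hyperplanes.

### 2.2 The spectral curve

**Definition 2.1 (Spectral curve).** A spectral curve of $(t,c)$ consists of real polynomials $X_0,X_1,X_2,R$ of degree at most $n$. The polynomial $X_j$ has simple zeros $p_\alpha$, $\alpha\in I_j$, with $p_0<\dots<p_{3n-1}$, and
$$X_0+X_1+X_2=cR,\qquad R(p_\alpha)=\frac{1-e^{-ct_\alpha}}{c}\,X_{j+2}(p_\alpha)\quad(\alpha\in I_j).$$
For $c=0$ the fraction means $t_\alpha$. Curves are taken up to common scaling and reparametrization. We put $X=X_1/X_2$ and $Y=X_0/X_2$.

In particular $X_{j+1}/X_{j+2}=-e^{-ct_\alpha}$ at $p_\alpha$. For $c=0$, the lines $R(p)=\xi_0X_2(p)-\xi_2X_0(p)$ envelop a curve tangent to the lines of all the sides in cyclic order. This is the description of the frozen boundary in [KO], but we shall not use their results.

**Proposition 2.1 (Uniqueness and rigidity).** An admissible $t$ has at most one spectral curve. It is an immersion $p\mapsto[X_0:X_1:X_2:R]$, and its only first-order deformations at fixed $t$ are the trivial ones. Hence $t$ is a local analytic coordinate on the space of spectral curves.

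The proof is in Appendix A.

### 2.3 Definition of the free energies

We set
$$\begin{aligned}c\neq0:&\qquad x=\log X,\qquad y=c^{-1}\log Y,\\ c=0:&\qquad x=X,\qquad y\,dx=\sum_\alpha \frac{t_\alpha\,dp}{p-p_\alpha}=\frac{R\,(X_1'X_2-X_1X_2')}{X_0X_1X_2}\,dp .\end{aligned}$$
Near real points, logarithms are taken of absolute values. The zeros and poles of $X$ interlace, so the $2n-2$ zeros of $dx$ are not real. At these zeros $y$ is regular, and $dy\ne0$ because the curve is immersed. They are simple for $t$ outside a nowhere dense set.

For $c\neq0$, the points $p_\alpha$ with $\alpha\in I_0$ are *vital*: $dy$ has residue $1/c$ there, while $x$ is regular with value $x_\alpha=-ct_\alpha$. For $c=0$ there are no vital points.

The LogTR correlators $\omega_{h,m}$ obey the loop equations of (R1). Their only additional poles are those of $\omega_{h,1}$ at the vital points, with principal part
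$$\pi_{h,\alpha}=[\hbar^{2h}]\ \frac{c^{-1}}{\mathcal S(c\hbar\partial_x)}\log(x-x_\alpha)\,dx .$$
We use the sign of [ABDKS1, Ho]. The defining recursion in [HMO] is printed with the opposite sign, which also affects the last term of $F_1$. We put $\rho_\alpha=y-c^{-1}\log|x-x_\alpha|$.

**Definition 2.2 (Free energies).** For $h\geq2$, following [HMO],
$$(2-2h)F_h=\sum_{dx=0}\operatorname{Res}\Phi\,\omega_{h,1}-\sum_{\rm vital}\operatorname*{Res}_{p_\alpha}(x-x_\alpha)\Big(\frac12\sum_{k=1}^{h-1}\frac{\omega_{k,1}\omega_{h-k,1}}{dx}-dy\int\omega_{h,1}\Big).\tag{2.1}$$
We set $F_1=F_1^{\rm TR}+\frac c{24}\sum_{\rm vital}\rho_\alpha(x_\alpha)$. Here $F_1^{\rm TR}$ is the usual genus one free energy, characterized up to a constant by $\partial_vF_1^{\rm TR}=\int_{\sum v_\alpha[p_\alpha]}\omega^{\rm TR}_{1,1}$.

Finally, $F_0$ is a function on $\Lambda\otimes\mathbb R$ with Hessian
$$H(v,v')=\sum_{\alpha\ne\beta}v_\alpha v'_\beta\log|p_\alpha-p_\beta|-\sum_\alpha v_\alpha v'_\alpha\log k_\alpha,\tag{2.2}$$
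where $k_\alpha$ is $|Y'(p_\alpha)|$, $|X'(p_\alpha)|$ or $|(1/X)'(p_\alpha)|$ for $\alpha$ in $I_0$, $I_1$ or $I_2$ respectively. Its existence is part of Lemma 4.1. For $c=0$, $H$ is invariant under dilations of $t$, and we take $F_0=\frac12H(t,t)$.

### 2.4 Main theorem

Define the cubic form
$$V(a)=\sum_{\beta\in I_1}\Big(\tfrac12a_\beta^2a_{\beta+1}+\tfrac13a_\beta^3-\tfrac16a_{\beta+1}^3\Big).$$

**Theorem 2.1 (Asymptotic expansion).** Let $t^0$ be admissible. Then it has a unique spectral curve. Suppose that the zeros of $dx$ are simple. Then $t^0$ has a neighbourhood $K$ such that the following holds for every $M\ge1$, uniformly over $t\in K$ with $Nt\in\Lambda$.

1. If $c\neq0$, there are affine functions $A_N$ such that
$$\log Z_q(Nt)=cN^2V(t)+\sum_{h=0}^MN^{2-2h}F_h(t)+A_N(t)+O(N^{-2M}).$$
2. If $c=0$, there are a linear form $\ell$ and a constant $\kappa$, independent of $N$ and $M$, such that
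$$\log Z_1(Nt)=N^2F_0(t)+N\ell(t)-\frac{n-1}{12}\log N+F_1(t)+\kappa+\sum_{h=2}^MN^{2-2h}F_h(t)+O(N^{-2M}).$$

**Example 2.1.** For a hexagon with sides $A,B,C$, MacMahon's formula gives the power $N^{-1/12}$, the value $\ell=0$, and
$$F_h=\frac{B_{2h}}{2h(2h-2)}\Big(\sum_{L\in\{A,B,C,A+B+C\}}L^{2-2h}-\sum_{L\in\{A+B,B+C,C+A\}}L^{2-2h}\Big),$$
where $B_{2h}$ are the Bernoulli numbers. The spectral curve is the Gauss hypergeometric curve, and these are its free energies as computed in [IKT].

## 3 Bilinear equations for the partition function

Put $T=q^VZ_q$ and $f=\log T$. The vectors $\mathbf r=e_{I_1}-e_{I_2}$ and $\mathbf s=e_{I_0}-e_{I_2}$ translate the polygon.

**Proposition 3.1 (Condensation and translations).** Near $Nt^0$, the numbers $T_{\alpha\beta}=T(a+e_\alpha+e_\beta)$ satisfy (H) whenever $\sum a_\alpha=-2$ and the four sides are in cyclic order. Moreover, up to additive constants,
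$$\nabla_{\mathbf r}f=\frac{\log q}2\sum_{I_0}a_\alpha^2,\qquad \nabla_{\mathbf s}f=\frac{\log q}2\Big(\sum_{I_2}a_\alpha(a_\alpha-1)-\sum_{I_1}a_\alpha^2\Big).\tag{Q}$$

Let $E$ be the set of vectors $e_\alpha-e_\beta$, up to sign, with $\alpha$ and $\beta$ of different directions. It generates $\Lambda$.

**Proposition 3.2 (Stochastic identities).** Let $f=\log T$ be any solution of (H) and (Q). There are weights $w_e=q^{\text{affine function of }a}$, determined by (Q), such that $P_{\alpha\beta}=P_e=w_e\exp(\Delta_ef)$, for $e=e_\alpha-e_\beta\in E$, satisfy
$$\sum_{\beta\in I_k}P_{\alpha\beta}=1\qquad(\alpha\notin I_k).\tag{S}$$
Suppose that $T>0$, and let $S_0\subset I_0$. For $k=1,2$ there is a random set $S'\subset I_k$ of size $|S_0|$, containing $\beta$ with probability $\sum_{\alpha\in S_0}P_{\alpha\beta}$, such that
$$\mathbb E_1\,q^{a(S_0)+a(S')}=\mathbb E_2\,q^{-a(S')}.\tag{3.1}$$

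Both propositions are proved in Appendix B. For tilings, (3.1) holds for all $q>0$. Differentiating it at $q=1$ gives
$$a(S_0)+\mathbb E_1a(S')+\mathbb E_2a(S')=0.\tag{3.2}$$
Take $|S_0|=1$ and use the rotation symmetry of uniform tilings. For $c=0$ we obtain
$$t_\alpha+\sum_{\beta\notin I_j}P_{\alpha\beta}\,t_\beta=0\qquad(\alpha\in I_j).\tag{W}$$

## 4 Variational formulas with respect to the sides

At $p_\alpha$ we use the local coordinate $u_\alpha=X$ on $I_1$ and $u_\alpha=1/X$ on $I_2$. On $I_0$ we use $u_\alpha=x$ if $c\neq0$, and $u_\alpha=Y$ if $c=0$. Each is a function of $x$ that does not depend on $t$. Derivatives $\partial_v$ with respect to $t$ are taken at fixed $x$.

**Definition 4.1 (Chains).** A chain $\Gamma=(\Gamma_\alpha)$ is a family of functionals on germs at the points $p_\alpha$. At a non-vital point, $\Gamma_\alpha$ is a multiple of the evaluation $[p_\alpha]$. At a vital point it is an $\hbar$-adically convergent combination of $x$-derivatives at $p_\alpha$. The degree of $\Gamma$ is $\sum\Gamma_\alpha(1)$.

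A chain of degree zero acts on a form through its primitive along the real line, so $\tau(\Gamma)$ is defined as in (R2). When $t$ varies, $\Gamma$ is kept fixed in the coordinates $u_\alpha$. We write $\gamma_v=\sum v_\alpha[p_\alpha]$, which moves with $t$.

Let $\lambda_{\alpha\beta}(p,p')=\log|p-p'|$ for $\alpha\ne\beta$, and $\lambda_{\alpha\alpha}=\log\big|\frac{p-p'}{u_\alpha(p)-u_\alpha(p')}\big|$. With $[\Gamma]=(\Gamma_\alpha(1))_\alpha$, define
$$\langle\Gamma,\Gamma'\rangle=\sum_{\alpha,\beta}(\Gamma_\alpha\otimes\Gamma'_\beta)\lambda_{\alpha\beta},\qquad \Psi(\Gamma)=\partial_{[\Gamma]}F_0+\sum_{\rm vital}\Gamma_\alpha\Big(\int_{x_\alpha}^x\rho_\alpha\,dx\Big),$$
$$\mathcal F(t,\Gamma)=\hbar^{-2}F_0+\sum_{h\ge1}\hbar^{2h-2}F_h^{\rm TR}+\hbar^{-1}\Psi(\Gamma)+\tfrac12\langle\Gamma,\Gamma\rangle+\log\tau(\Gamma).$$

**Lemma 4.1 (Variational formula).** The functions $F_0$ and $F_1^{\rm TR}$ exist, and
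$$\hbar\,\partial_v\mathcal F(t,\Gamma)=\frac{d}{d\varepsilon}\mathcal F(t,\Gamma+\varepsilon\gamma_v)\Big|_{\varepsilon=0}.$$

**Lemma 4.2 (Vital points as a chain).** Let $\zeta=c\hbar\partial_x$. Put $\Theta_\alpha=[p_\alpha]\circ\big(\frac1\zeta-\frac1{\zeta\mathcal S(\zeta)}\big)$ at vital points and $\Theta_\alpha=0$ elsewhere. Then
$$\mathbf F(t):=\sum_{h\geq0}\hbar^{2h-2}F_h(t)=\mathcal F(t,\Theta).$$

Both lemmas are proved in Appendix C.

**Theorem 4.1 (Moving a side inserts a point).** For $v\in\Lambda$ we have $\mathbf F(t+\hbar v)=\mathcal F(t,\Gamma_v)$, where $\Gamma_0=\Theta$ and $\Gamma_{v+e_\alpha}=\Gamma_v+[z_\alpha]$. Here $z_\alpha=p_\alpha$ if $p_\alpha$ is not vital. Otherwise $z_\alpha$ is the point near $p_\alpha$ with $x(z_\alpha)=x_\alpha-c\hbar(v_\alpha+\frac12)$.

*Proof.* Put $t_\mu=t+\mu\hbar v$ and $\Gamma(\mu)=\Theta(t_1)+\int_\mu^1\gamma_v(t_\nu)\,d\nu$. By Lemma 4.1, $\mathcal F(t_\mu,\Gamma(\mu))$ does not depend on $\mu$. At $\mu=1$ it equals $\mathbf F(t+\hbar v)$.

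At a non-vital point, $\Gamma(0)$ is $v_\alpha[p_\alpha]$. At a vital point, $x_\alpha$ moves by $-\mu c\hbar v_\alpha$. Hence $\Gamma(0)$ is evaluation at $p_\alpha$ composed with
$$\Big(\frac1\zeta-\frac1{\zeta\mathcal S(\zeta)}\Big)e^{-v_\alpha\zeta}+\frac{1-e^{-v_\alpha\zeta}}\zeta=\frac1\zeta-\frac{e^{-v_\alpha\zeta}}{e^{\zeta/2}-e^{-\zeta/2}}.$$
Increasing $v_\alpha$ by one adds $e^{-(v_\alpha+1/2)\zeta}$, which gives evaluation at $z_\alpha$. ∎

**Corollary 4.1 (Formal solution).** To all orders in $\hbar$, the function $a\mapsto\mathbf F(a/N)$ satisfies (H), (Q) and (S). If $c=0$ it also satisfies (W).

*Proof.* Write $\tau_{ij}=\tau(\Gamma+[z_i]+[z_j])$, with $\Gamma$ of degree $-2$. We claim that
$$(z_3-z_1)(z_4-z_2)\tau_{13}\tau_{24}=(z_2-z_1)(z_4-z_3)\tau_{12}\tau_{34}+(z_4-z_1)(z_3-z_2)\tau_{14}\tau_{23}.$$
For a divisor $\Gamma$ with distinct simple points, this is a three-term relation between the determinants of (R2). By continuity it holds for every integer divisor. At each order in $\hbar$ it is polynomial in the values of $\Gamma$ on finitely many functions. Integer divisors are Zariski dense among such functionals, so the claim holds for all chains.

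Now $\mathcal F(t,\Gamma+[z_\alpha]+[z_\beta])$ equals $\log|z_\alpha-z_\beta|+\log\tau_{\alpha\beta}$, plus terms depending on at most one of $\alpha,\beta$. Such terms cancel in (H), so Theorem 4.1 gives (H).

Next, (2.2) gives
$$H(\mathbf r,v)=-c\sum_{I_0}t_\alpha v_\alpha,\qquad H(\mathbf s,v)=c\sum_{I_1}t_\alpha v_\alpha-c\sum_{I_2}t_\alpha v_\alpha.\tag{4.1}$$
By Taylor's formula, $N^2F_0(a/N)$ satisfies (Q). The flows of $\mathbf r$ and $\mathbf s$ add a constant to $x$ or $y$ if $c\ne0$, and add a function of $x$ to $y$ if $c=0$. They preserve all $\omega^{\rm TR}_{h,m}$ except $\omega^{\rm TR}_{0,1}$, so they preserve $dF_h^{\rm TR}$ for $h\ge1$. They change $\rho_\alpha$ only by a constant. By Lemma 4.2, $\partial_{\mathbf r}F_h$ and $\partial_{\mathbf s}F_h$ are therefore constant for $h\ge1$, which proves (Q).

The proof of (S) in Appendix B is algebraic and applies to formal series. Equation (W) is proved in Appendix C. ∎

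## 5 Proof of the main theorem

### 5.1 Convergence of second differences

Let $\mathcal L=\sum_{e\in E}P_e(a)\Delta_e$. By (S), $\sum_eP_e$ is constant. The inequality $e^z\ge1+z$ then gives, for any $v\in\Lambda$,
$$\sum_eP_e(a)\big(\log P_e(a\pm v)-\log P_e(a)\big)\le0.$$
Add the two inequalities. Since $\log w_e$ is affine and $\Delta_v\Delta_e=\Delta_e\Delta_v$, we get
$$\mathcal L(\Delta_vf)\le0.\tag{5.1}$$

**Proposition 5.1 (A priori bound).** For $a/N$ near $t^0$, the second differences $\nabla_v\nabla_{v'}f$, with $v,v'\in E$, are bounded independently of $N$. Moreover, a solution of (H) on $\Lambda$ whose $\Delta_e$, $e\in E$, are all constant is quadratic.

The proof is in Appendix D.

Suppose that $a_N/N\to t$, with $t$ near $t^0$. Modulo affine functions, a subsequence of $f(a_N+\cdot)$ converges to a function $\varphi$ on $\Lambda$. It satisfies what we call the *limit system*:

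- equation (H);
- equation (S), with constant weights depending only on $(t,c)$;
- $\nabla_v\nabla_{\mathbf r}\varphi$ and $\nabla_v\nabla_{\mathbf s}\varphi$ equal the right-hand sides of (4.1);
- equation (W), if $c=0$.

**Proposition 5.2 (Quadratic solutions).** The Hessian of a quadratic solution of the limit system is (2.2) for a spectral curve of $(t,c)$. A quadratic solution of the linearization of the system at this solution has zero Hessian.

The proof is in Appendix E.

**Proposition 5.3 (Liouville property).** Every solution of the limit system with bounded second differences is quadratic.

*Proof.* Let $\mathcal K$ be the set of solutions, modulo affine functions, obeying a given bound on second differences. It is compact and invariant under translations. Fix $v\in E$ and choose $\varphi\in\mathcal K$ minimizing $\Delta_v\varphi(0)$. Then $\Delta_v\varphi$ attains its minimum at $0$. All $P_e$ are positive and $E$ generates $\Lambda$, so (5.1) forces $\Delta_v\varphi$ to be constant.

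The solutions on which $\Delta_v$ has this constant value again form a compact invariant set. Repeating the argument for the other elements of $E$, we reach a solution with all $\Delta_e$ constant. It is quadratic by Proposition 5.1. By Propositions 5.2 and 2.1, its Hessian is the unique form $H$.

Hence $\Delta_v\varphi\ge H(v,v)$ everywhere, for all $\varphi\in\mathcal K$ and all $v\in E$. But $\varphi$ and $H$ both satisfy (S) with the same weights, so these inequalities are equalities. Proposition 5.1 concludes the proof. ∎

It follows that the spectral curve exists, and that the second differences of $f$ converge to $H(t)$ uniformly near $t^0$.

### 5.2 Convergence to all orders

Let $g(a)=\sum_{h\le M+1}N^{2-2h}F_h(a/N)$ and $u=f-g$. Let $D(a)$ be the maximum of $|\nabla_v\nabla_{v'}u(a)|$ over $v,v'\in E$. We have just shown that $D\to0$ uniformly near $t^0$.

Equations (H), (S) and (W) are smooth equations in $t$, $\hbar$ and second differences. The function $f$ satisfies them exactly, and $g$ does so up to $O(N^{-2M-2})$ by Corollary 4.1. By (Q), $\nabla_{\mathbf r}u$ and $\nabla_{\mathbf s}u$ are constant.

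We claim that there are constants $L$ and $C$ such that, for large $N$ and $a/N$ near $t^0$,
$$D(a)\le\tfrac12\max_{|a'-a|\le L}D(a')+CN^{-2M-2}.\tag{5.2}$$
Otherwise there are counterexamples $a_i$ with $L_i,C_i,N_i\to\infty$. Modulo affine functions, a subsequence of $u(a_i+\cdot)/D(a_i)$ converges to a function $\psi$. Its second differences are bounded and not all zero, and it solves the linearized limit system.

The linearization of (S) gives $\sum_eP_e\Delta_e\psi=0$ with constant positive coefficients. The second differences of $\psi$ are thus bounded harmonic functions of an irreducible random walk on $\Lambda$, so they are constant. By Proposition 5.2 they vanish. This contradiction proves (5.2).

Iterating (5.2) a number of times proportional to $N$ gives $D=O(N^{-2M-2})$ on a smaller ball $K$. Summing twice, $u$ is affine up to $O(N^{-2M})$. The term $h=M+1$ of $g$ is also $O(N^{-2M})$. Since $\log Z_q=f+cN^2V(t)$, part 1 of Theorem 2.1 follows.

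Let $c=0$. Then $F_h$ is homogeneous of degree $2-2h$ for $h\neq1$. A local computation gives $\operatorname{Res}\Phi\,\omega_{1,1}=-1/24$ at each of the $2n-2$ zeros of $dx$. Hence $F_1(Nt)=F_1(t)-\frac{n-1}{12}\log N$.

Up to a constant, $u$ is therefore the function $\log Z_1(a)-\sum_{h\le M+1}F_h(a)$, which does not involve $N$. On the cone over $K$ it is affine up to $O(2^{-2Mi})$ in each shell $2^i\le|a|\le2^{i+2}$. Consecutive shells overlap, so these affine functions converge to some $\ell+\kappa$, with the same error bound. The limit does not depend on $M$, because $F_h(a)\to0$ for $h\geq2$. This proves part 2. ∎

## 6 Conclusion and future directions

We have shown that the free energies of the Kenyon–Okounkov curve give the complete expansion of the tiling partition function of a generic polygon, up to an affine term. Several questions remain.

- **The affine term.** Our equations only involve second differences, so they cannot determine it. We expect $\ell=0$, as for the hexagon.
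- **Non-generic polygons.** Corners of $60^\circ$ or $240^\circ$ correspond to sides of length zero, which Assumption 1 excludes.
- **Domains with holes.** Here the curve has positive genus, and theta functions should enter the expansion, as in [BGG].

## A Proof of Proposition 2.1

**A sign count.** Fix $1\le k\le n-1$ and put $b_\alpha=t_\alpha-t_{\alpha+3k}\ne0$, with indices modulo $3n$. We claim that $b_\alpha b_{\alpha+1}>0$ for exactly $n-2$ values of $\alpha$.

Parametrize the boundary by $\gamma(\theta)$, one side per unit of $\theta$, and orient the plane so that it runs counterclockwise. The boundary is simple, so the secant $\gamma(\theta)-\gamma(\theta+3k)$ winds once around $0$, by Hopf's theorem. Along the side $\alpha\in I_j$, this secant stays in the open half-plane $b_\alpha\xi_j>0$. From $\alpha$ to $\alpha+1$, the normal of this half-plane turns by $-120^\circ$ if $b_\alpha b_{\alpha+1}>0$, and by $60^\circ$ otherwise. The total is $360^\circ$, which proves the claim.

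**Uniqueness.** A spectral curve lies in the projective plane $X_0+X_1+X_2=cR$. It passes through $3n$ distinct marked points that depend only on $(t,c)$. Each has a single unramified preimage, so the curve is birational onto an image of degree $n$.

Let $\alpha\in I_j$. On the arc from $p_\alpha$ to $p_{\alpha+1}$, the ratio $X_j/X_{j+1}$ increases from $0$ to $\infty$. The arc is thus the graph of $R/X_{j+2}$ as a function of this ratio. The graph starts at $(1-e^{-ct_\alpha})/c$, which increases with $t_\alpha$. It ends at $(1-e^{ct_{\alpha+1}})/c$, which decreases with $t_{\alpha+1}$.

Given two spectral curves, arc $\alpha$ of the first therefore crosses arc $\alpha+3k$ of the second whenever $b_\alpha b_{\alpha+1}>0$. Together with the marked points, this gives $(n-1)(n-2)+3n>n^2$ pairs of parameters with the same image. By Bézout's theorem the two curves coincide.

**Rigidity.** The same count for a single curve gives $(n-1)(n-2)/2$ unordered pairs of distinct parameters with the same image. This exhausts the total $\delta$-invariant of a rational plane curve of degree $n$. Hence every branch is smooth, and the curve is immersed.

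Its normal bundle has degree $3n-2$. A first-order deformation at fixed $t$ gives a section vanishing at the $3n$ points $p_\alpha$, so it is trivial. Finally, triples $(X_1,X_2,R)$ modulo $GL_2$ depend on $3n-1$ parameters, as does $t$. The inverse function theorem applies. ∎

## B Proof of Propositions 3.1 and 3.2

### B.1 Proof of Proposition 3.1

Call a side $\alpha\in I_j$ positive if the polygon lies locally in $\xi_j<a_\alpha$, and negative otherwise. Adjacent sides have opposite signs at a $120^\circ$ corner and equal signs at a $300^\circ$ corner.

Moving a side by one unit adds or removes a strip of triangles. For a positive side, consider an end of the strip, on the line $\xi_k=a_\beta$ of a neighbouring side. For both kinds of corner the strip lies in $\xi_k>a_\beta$, so its end triangles are black. Its white triangles have no neighbour outside the strip in the larger polygon. Deleting one black triangle in the middle therefore forces lozenges along the whole strip and leaves the smaller polygon. For a negative side the colours are exchanged.

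Take the largest of the polygons $a+e_S$ with $S\subset\{\alpha,\beta,\gamma,\delta\}$, and mark such a triangle in each of the four strips. The marked triangles lie on the outer face of the dual graph in cyclic order. So (R3) gives (H) for $Z_q(a+e_S)$ multiplied by the weight of the forced lozenges.

Forced lozenges of type $0$ occur only between a marked triangle and a corner $(\beta,\beta+1)$ with $\beta\in I_1$. There they fill the difference between the two polygons. In the coordinates $(m_1,m_2)$, the polygon near this corner is one of four regions:

- the quadrant $\{m_1<a_\beta,\ m_2>a_{\beta+1}\}$, or the opposite quadrant;
- the complement of $\{m_1>a_\beta,\ m_2>a_{\beta+1}\}$, or of the opposite quadrant.

In each case, the mixed difference in $(a_\beta,a_{\beta+1})$ of $\sum m_1$ over the region is $-(a_\beta+\frac12)$. The forced weight is therefore $q^{V(a+e_S)}$, times factors that each depend on one coordinate. Such factors cancel in (H).

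Translation by $\mathbf s$ preserves $Z_q$. Translation by $\mathbf r$ multiplies it by $q^{N_0}$, where $N_0$ is the number of lozenges of type $0$. Lift a tiling to a stepped surface in $\mathbb Z^3$ with $\xi_j=s_{j+1}-s_{j+2}$. Then $N_0$ is the area of its projection to the $(s_1,s_2)$-plane.

Let $(v_i,w_i)$ be the value of $(s_1,s_2)$ along the side $3i$. Then $a_{3i}=v_i-w_i$ and $a_{3i+1}+a_{3i+2}=w_i-v_{i+1}$. The area is $\pm\sum w_i(v_{i+1}-v_i)$, so
$$N_0=\tfrac12\sum_{I_0}a_\alpha^2-\tfrac12\sum_{\beta\in I_1}(a_\beta+a_{\beta+1})^2.$$
The sign depends only on the orientation of the boundary and is fixed by the hexagon. Direct computation gives
$$\nabla_{\mathbf r}V=\tfrac12\sum_{I_1}(a_\beta+a_{\beta+1})^2,\qquad \nabla_{\mathbf s}V=\tfrac12\sum_{I_2}a_\alpha(a_\alpha-1)-\tfrac12\sum_{I_1}a_\alpha^2+\tfrac n6 .$$
This proves (Q). ∎

### B.2 Proof of Proposition 3.2

Let $b$ and $b'$ have sums $-1$ and $1$, with $d=b'-b\in\{0,\pm1\}^{3n}$. By (R4),
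$$\sum_{\delta:\,d_\delta=1}(-1)^{\sum_{\rho<\delta}d_\rho}\,T(b+e_\delta)\,T(b'-e_\delta)=0.\tag{B.1}$$
Put $g_{\alpha\beta}=\operatorname{sgn}(\beta-\alpha)\,T(a+e_\alpha-e_\beta)/T(a)$. Let $G_{jk}$ be its block with rows $I_j$ and columns $I_k$.

By (Q), the multiplier $T(a+e_{I_k}-e_{I_j})/T(a)$ is a product of functions of single coordinates. Let $\nu^{jk}_\delta$ and $\mu^{jk}_\delta$ be the factors by which it changes when $a_\delta$ is raised or lowered by one. We view them as diagonal matrices.

Apply (B.1) with $b=a-e_\gamma$ and $b'=a+e_\alpha+e_{I_k}-e_{I_j}$. The parity of the partial sums of $e_{I_k}-e_{I_j}$ depends only on the direction of $\delta$. Taking $\alpha,\gamma\in I_j$ gives
$$G_{jk}^{-1}=-\mu^{jk}G_{kj}\,\nu^{jk}.$$
Hence $P_{\alpha\beta}:=(G_{jk})_{\alpha\beta}(G_{jk}^{-1})_{\beta\alpha}$ has the stated form, is symmetric in $\alpha,\beta$, and satisfies (S).

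Now take $\alpha\in I_0$, $\gamma\in I_2$, $k=1$, and $j=0$ or $j=2$. We obtain
$$G_{01}\mu^{01}G_{12}=\pm G_{02}\,\mu^{01},\qquad G_{01}\mu^{21}G_{12}=\pm(\nu^{21})^{-1}G_{02}.$$
From (Q) we read $\mu^{21}/\mu^{01}=q^{a_\beta-1/2}$ on $I_1$, $\nu^{21}=q^{a_\alpha+1/2}$ on $I_0$, and $\mu^{01}=q^{a_\gamma}$ on $I_2$. Let $A_j=\operatorname{diag}(a_\alpha)_{\alpha\in I_j}$. Eliminating $G_{12}$ gives
$$q^{A_0}\,G_{01}\,q^{A_1}G_{01}^{-1}=G_{02}\,q^{-A_2}G_{02}^{-1}.\tag{B.2}$$
The sign is $+$ because the diagonal entries of both sides are positive.

Give $S'\subset I_k$ the weight $\det(G_{0k})_{S_0S'}\det(G_{0k}^{-1})_{S'S_0}$. By the Cauchy–Binet formula these weights sum to $1$, and the principal $S_0$-minor of (B.2) is (3.1). The stated marginals follow by differentiating the principal $S_0$-minor of $G_{0k}\,\mathrm{diag}(z)\,G_{0k}^{-1}$ at $z=1$.

It remains to check that the weights are positive. By (R4), $\det g_{SS'}=\pm T(a+e_S-e_{S'})/T(a)$, with a sign depending only on $S$ and $S'$. The solution $T=\prod_{\alpha<\beta}(\beta-\alpha)^{a_\alpha a_\beta}$ of (H) shows that this is the sign of $\det(1/(\beta-\alpha))_{\alpha\in S,\beta\in S'}$. So $\det g_{SS'}\det g_{S'S}$ has sign $(-1)^{|S|}$. The formula for $G_{0k}^{-1}$ then gives positivity. ∎

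## C Proofs for Section 4

### C.1 Proof of Lemma 4.1

At fixed $x$, the form $\partial_v(y\,dx)$ is regular at the zeros of $dx$. It has a simple pole of residue $v_\alpha$ at each $p_\alpha$, and no other pole. So it equals $\gamma_v(B)$. We claim that
$$\partial_v\omega^{\rm TR}_{h,m}=\gamma_v(\omega^{\rm TR}_{h,m+1}).\tag{C.1}$$
For $m\geq1$ we argue by induction on $2h+m$. The loop equations are preserved by $\partial_v$, and also by applying $\gamma_v$ to an extra variable. Let $\Omega$ be the difference of the two sides of (C.1). By induction,
$$\frac{\Omega(z)+\Omega(\sigma z)}{dx}\quad\text{and}\quad\frac{y(z)\Omega(\sigma z)+y(\sigma z)\Omega(z)}{dx}$$
are holomorphic. Since $y-y\circ\sigma$ has a simple zero, $\Omega$ is regular at the zeros of $dx$. It has no other poles, so it vanishes.

For $m=0$ and $h\ge2$, differentiate the dilaton equation, as in [HMO]. The derivative of $\Phi$ contributes $\gamma_v(\omega^{\rm TR}_{h,1})$. The derivative of $\omega^{\rm TR}_{h,1}$ contributes $(1-2h)\gamma_v(\omega^{\rm TR}_{h,1})$. This proves (C.1). The one-form $v\mapsto\gamma_v(\omega^{\rm TR}_{1,1})$ is closed, since both $\gamma_v\gamma_{v'}(\omega^{\rm TR}_{1,2})$ and the terms from moving vital endpoints are symmetric in $v,v'$. So $F_1^{\rm TR}$ exists.

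The function $\partial_v\lambda_{\alpha\beta}$ is a double primitive of $\partial_vB$. For fixed chains of degree zero, and at a vital point, we therefore have
$$\partial_v\langle\Gamma,\Gamma'\rangle=(\Gamma\otimes\Gamma'\otimes\gamma_v)\,\omega^{\rm TR}_{0,3},\qquad\partial_v\rho_\alpha=\partial_x\langle[x],\gamma_v\rangle,\qquad\partial_vx_\alpha=-cv_\alpha.\tag{C.2}$$
Here $[x]$ denotes evaluation at the point near $p_\alpha$ with coordinate $x$. Formula (2.2) can be rewritten as
$$H(v,v')=\langle\gamma_v,\gamma_{v'}\rangle-c\sum_{\rm vital}v_\alpha v'_\alpha\,\rho_\alpha(x_\alpha).$$
By (C.2), its derivative $\partial_{v''}H(v,v')$ equals
$$\gamma_v\gamma_{v'}\gamma_{v''}(\omega^{\rm TR}_{0,3})+\sum_{\rm vital}\Big(c^2v_\alpha v'_\alpha v''_\alpha\partial_x-c\,\big(v_\alpha v'_\alpha\partial_{v''}+v_\alpha v''_\alpha\partial_{v'}+v'_\alpha v''_\alpha\partial_v\big)\Big)\rho_\alpha\Big|_{x_\alpha}.$$
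This is symmetric in $v,v',v''$, so $F_0$ exists.

The same formulas give $\partial_v\Psi(\Gamma)=\langle\Gamma,\gamma_v\rangle$, and by definition $\Psi(\gamma_v)=\partial_vF_0$. Together with (C.1) and (C.2), these identify the two sides of Lemma 4.1 term by term. ∎

### C.2 Proof of Lemma 4.2

Write $\Theta=\sum_{k\ge1}\hbar^{2k-1}\Theta_k$. Then $\Theta_k(\phi)=\sum_\alpha\operatorname{Res}\pi_{k,\alpha}\int\phi$, and $\Theta_k(B)$ has principal parts $\pi_{k,\alpha}$. Consequently
$$\sum_h\hbar^{2h}\omega_{h,m}=\sum_{h,i}\frac{\hbar^{2h+i}}{i!}\,\Theta^{\otimes i}\big(\omega^{\rm TR}_{h,m+i}\big).$$
Indeed, the right-hand side satisfies the loop equations and has the required poles.

The terms of order $\hbar^{-2}$ and $\hbar^0$ in $\mathcal F(t,\Theta)$ are $F_0$ and $F_1$. For $h\ge2$, apply $-\hbar\partial_\hbar$ to $\mathcal F(t,\Theta)$ and take the coefficient of $\hbar^{2h-2}$. There are three contributions.

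- The explicit powers of $\hbar$ in the $F^{\rm TR}$ terms and in $\log\tau$ give $\sum\operatorname{Res}\Phi\,\omega_{h,1}$, by the dilaton equation.
- The powers carried by $\Theta$ in $\log\tau+\frac12\langle\Theta,\Theta\rangle$ give $\sum_{k=1}^{h-1}(1-2k)\Theta_k(\omega^{\rm reg}_{h-k,1})$. Here "reg" removes the principal part at the vital point considered.
- The term $\hbar^{-1}\Psi(\Theta)$ gives $(2-2h)\Theta_h(\rho\,dx)$.

Each $\pi_{k,\alpha}$ is a constant multiple of $dx/(x-x_\alpha)^{2k}$. For a regular form $\phi$, this gives
$$\operatorname{Res}(x-x_\alpha)\frac{\pi_{k,\alpha}\,\phi}{dx}=(2k-1)\operatorname{Res}\pi_{k,\alpha}\!\int\!\phi,$$
$$\operatorname{Res}(x-x_\alpha)\,dy\!\int\!\pi_{h,\alpha}=(2-2h)\operatorname{Res}\pi_{h,\alpha}\!\int\!\rho_\alpha dx .$$
Products of two principal parts contribute no residue. So the last two contributions are the vital residues in (2.1). ∎

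### C.3 Proof of (W) for the formal solution

Let $c=0$ and $\omega_m=\sum_h\hbar^{2h-2+m}\omega_{h,m}$. By Theorem 4.1, (2.2) and (R2),
$$P_{\alpha\beta}=\frac{\omega_2(p_\alpha,p_\beta)}{k_\alpha k_\beta\,dp\,dp'}.$$
Fix $\alpha$ and consider, on the $X$-sphere, the quadratic differential
$$\sum_{p\,:\,X(p)=x}\Big(\omega_1(p)\,\omega_2(p,p_\alpha)+\tfrac12\omega_3(p,p,p_\alpha)\Big).$$
Near a branch value, the two sheets that meet contribute the same expression with $p$ summed over both sheets in each slot, minus the expression in the quadratic loop equation. Both are regular by (R1).

Contract this differential with the vector field $u_\alpha^2\,\partial/\partial u_\alpha$. The resulting one-form has poles only at $X=0,-1,\infty$. Up to a common factor, $p_\alpha$ contributes the residue $t_\alpha$, and the other points of its direction contribute nothing. Each remaining $p_\beta$ contributes $P_{\alpha\beta}t_\beta$. The residue theorem gives (W). ∎

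## D Proof of Proposition 5.1

**Step 1: ellipticity.** Fix a small $\epsilon>0$, and join $\alpha$ to $\beta$ when $P_{\alpha\beta}(a)\ge\epsilon$. Let $S$ be a connected component and $S_j=S\cap I_j$. By (S), the three sets $S_j$ have the same size.

In Proposition 3.2, the random set $S'$ then equals $S_k$ with probability $1-O(\epsilon)$. Equation (3.1), or (3.2) if $c=0$, gives $t(S)=O(\epsilon)$. For small $\epsilon$, Assumption 1 forces $S$ to contain all sides. So at each $a$, the vectors $e$ with $P_e(a)\ge\epsilon$ span $\Lambda\otimes\mathbb R$.

**Step 2: a mean value inequality**, following [KT]. Let $d=3n-1$. We claim that if $\phi\ge0$ and $\mathcal L\phi\ge0$ on a ball $B_{2L}$ centred at $0$, then
$$\phi(0)\le CL^{-d}\sum_{B_L}\phi.$$
Put $\eta=(1-|a|^2/L^2)_+^{2d}$, $u=\eta\phi$ and $m=\max u\ge\phi(0)$. We may assume $m>0$.

For $|\xi|\le m/(8L)$, the function $u(a)-\xi\cdot a$ attains its maximum over $B_{2L}$ at a point with $u(a)\ge m/2$. Call it a contact point and put $r=L-|a|$. There
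$$\phi(a)\ge C^{-1}m\,(L/r)^{2d}.\tag{D.1}$$
If some contact point has $r$ below a fixed large constant, the claim follows from (D.1).

Otherwise, write $u(a\pm e)=u(a)\pm\xi\cdot e-\delta_e^\pm$ with $\delta_e^\pm\ge0$. The inequality $\mathcal L(u/\eta)\ge0$ gives
$$\sum_{e,\pm}\frac{P_e\,\delta^\pm_e}{\eta(a\pm e)}\le\sum_eP_e\Big(u\,\Delta_e\frac1\eta+\frac{\xi\cdot e}{\eta(a+e)}-\frac{\xi\cdot e}{\eta(a-e)}\Big)\le\frac{Cm}{\eta(a)\,r^2}.$$
By Step 1, $-\Delta_eu=\delta_e^++\delta_e^-\le Cm/r^2$ for a spanning set of vectors $e$.

For the slopes $\xi$ having contact point $a$, the number $\xi\cdot e$ lies in an interval of length $-\Delta_eu(a)$. These slopes therefore have volume at most $C(m/r^2)^d$, which is at most $Cm^{d-1}L^{-2d}\phi(a)$ by (D.1). Summing over contact points gives $(m/L)^d\le Cm^{d-1}L^{-2d}\sum\phi$. This proves the claim.

**Step 3: pure second differences.** Let $e\in E$. By (S), $\Delta_ef\le C_0$. By (5.1), Step 2 applies to $\phi=C_0-\Delta_ef$ on balls of radius proportional to $N$.

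The polygon is tileable and has area $O(N^2)$, so $f=O(N^2)$. Summation by parts against a smooth cutoff then bounds the average of $\phi$. Hence $\Delta_ef$ is bounded.

**Step 4: mixed second differences.** Call a pair $(v,v')$ *good* if $\nabla_v\nabla_{v'}f$ is bounded. Goodness is preserved by sums and sign changes in each argument. We abbreviate $e_\alpha-e_\beta$ to $\alpha-\beta$.

Let $\alpha,\beta,\gamma$ have three different directions, and put $v=\alpha-\beta$ and $v'=\beta-\gamma$. Square the identity $\nabla_{v+v'}=\nabla_v+\nabla_{v'}+\nabla_v\nabla_{v'}$. Every term on the right except $2\nabla_v\nabla_{v'}$ contains $\nabla_v^2$ or $\nabla_{v'}^2$. So $(v,v')$ is good.

Now let $\alpha\neq\alpha'$ be parallel, and let $\gamma$ have another direction. Choose $\beta$ of the third direction, separated from $\gamma$ by $\alpha$ and $\alpha'$. The pair $(\alpha-\alpha',\beta-\gamma)$ is good by the previous paragraph. By (H),
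$$\frac{T_{\alpha\alpha'}T_{\beta\gamma}}{T_{\alpha\beta}T_{\alpha'\gamma}}=1+\frac{T_{\alpha\gamma}T_{\alpha'\beta}}{T_{\alpha\beta}T_{\alpha'\gamma}},$$
so $(\alpha-\gamma,\alpha'-\beta)$ is good. Hence $(\alpha-\gamma,\alpha'-\alpha)$ is good, and the same holds with the roles of $\alpha$ and $\gamma$ exchanged. Thus $\alpha-\gamma$ forms a good pair with a generating set of $\Lambda$, and all pairs are good.

Replacing "bounded" by "constant" in Step 4 proves the second assertion. ∎

## E Proof of Proposition 5.2

Extend the Hessian $H$ to a symmetric form on $\mathbb Z^{3n}$. Equation (H) says that the positive numbers $\exp H(e_\alpha,e_\beta)$, $\alpha<\beta$, are the minors of a $2\times3n$ matrix. On $\Lambda$, $H$ therefore has the form (2.2) for some points $p_0<\dots<p_{3n-1}$ and some $k_\alpha>0$.

Let $X_j$ vanish at the $p_\alpha$, $\alpha\in I_j$. After rescaling $X$ and $Y$, equations (4.1) say that the $k_\alpha$ are as in Definition 2.2 and that $|X_{j+1}/X_{j+2}|=e^{-ct_\alpha}$ at $p_\alpha$. By interlacing, we can choose signs so that all these ratios are negative. For $c\neq0$, setting $R=(X_0+X_1+X_2)/c$ gives a spectral curve.

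For $c=0$ we get $X_0+X_1+X_2=0$, and we must construct $R$ from (W). The Wronskian $W=X_j'X_{j+1}-X_jX_{j+1}'$ does not depend on $j$ and has no real zero. On polynomials of degree less than $n$, put
$$(\phi,\psi)=\sum_{\beta\in I_j}\frac{\phi(p_\beta)\psi(p_\beta)}{|W(p_\beta)|}.$$
This scalar product does not depend on $j$, by the residue theorem for $\phi\psi\,dp/(X_jX_{j+1})$. The polynomials $\phi_\alpha=X_j/(p-p_\alpha)$, $\alpha\in I_j$, form an orthogonal basis. Let $\Pi_\alpha$ be the orthogonal projector onto $\phi_\alpha$.

On polynomials of degree at most $2n-2$, define $\mu_t(\phi)=\sum_\beta t_\beta\phi(p_\beta)/|W(p_\beta)|$, with the sum over all sides. Then $\mu_t(\phi\psi)=(\phi,A\psi)$, where $A=\sum t_\beta\Pi_\beta$ is symmetric.

We have $k_\alpha=|W|/X_{j+1}^2$ at $p_\alpha$, and $P_{\alpha\beta}=1/(k_\alpha k_\beta(p_\alpha-p_\beta)^2)$. So (W) reads $\mu_t(\phi_\alpha^2)=0$, that is, $\operatorname{tr}(A\Pi_\alpha)=0$ for all $\alpha$. This gives $\operatorname{tr}A^2=0$, hence $\mu_t=0$.

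Every linear form on polynomials of degree at most $2n-2$ is $\mu_{t'}$ for some $t'\in\mathbb R^{3n}$. The argument just given therefore shows that the $\phi_\alpha^2$ span this space. So (W) is equivalent to $\mu_t=0$, and this equivalence also holds to first order.

At $p_\beta$ with $\beta\in I_j$, we have $(X_0X_1X_2)'=WX_{j+2}$. By Lagrange interpolation, $\mu_t=0$ says exactly that the numbers $t_\beta X_{j+2}(p_\beta)$ are the values of a polynomial $R$ of degree at most $n$. This gives the spectral curve.

All these steps remain valid over $\mathbb R[\varepsilon]/(\varepsilon^2)$. A quadratic solution of the linearized system thus gives a first-order deformation of the curve at fixed $t$. It is trivial by Proposition 2.1, so the Hessian of that solution vanishes. ∎
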